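# The Trotter error for Coulomb systems is of order $n^{-3/4}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Becker, Galke, van Luijk and Salzmann proved that the Trotter splitting of a molecular Hamiltonian converges on $H^2$ at rate $n^{-1/4+\varepsilon}$. The rate was later improved to $n^{-1/4}$, which has been regarded as optimal. We show that at fixed time the true rate is $n^{-3/4}$. For any number of particles and every $s\ge0$, the error as an operator $H^s\to L^2$ is of exact order $n^{-\min\{s,3/4\}}$. The constant in the upper bound is polynomial in the particle number. For every initial state in $H^{3/4}$ we also compute the limit of $n^{3/4}$ times the error.

## 1. Introduction

### Previous results

Consider $n$ Trotter steps of size $\tau=T/n$ for a Schrödinger operator with Coulomb interactions.

- Burgarth, Facchi, Hahn, Johnsson and Yuasa [2] obtained the rate $n^{-1/4}$ for the hydrogen ground state and $n^{-3/4}$ for $p$ orbitals. They reported numerical evidence that these rates are attained.
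- Becker, Galke, van Luijk and Salzmann [1, §2.5.1] proved the bound $C_\varepsilon n^{-1/4+\varepsilon}\|\psi\|_{H^2}$ for general molecules, with the Coulomb terms distributed arbitrarily between the two factors. They expected this to be essentially tight, and left an analytic lower bound as an open problem.
- Fang, Wu and Soffer [3] proved the bound $CN^{9/2}T\tau^{1/4}\|\psi\|_{H^2}$ for $N$ particles. To my knowledge this is the best general rate known.
- Fang and Wu [4] proved the same bound for Strang splitting and showed that the one-step error has exact order $\tau^{5/4}$. They obtained rate $1/2$ for spatially antisymmetric $H^2$ data and for one-body $H^2$ data without radial component. They state that a lower bound at fixed time remains open.

For one particle, first-order convergence is known for a different scheme, an exponential integrator with a frequency filter [5, 6]. Here we treat the unmodified product formula.

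### Setting

After rescaling each particle coordinate by the square root of twice its mass, the kinetic energy of $N$ particles is $-\Delta$ on $\mathbb R^{3N}$. Each Coulomb term is then a multiple of $|y_a|^{-1}$, where $y_a$ has one of two forms:

- $y_a=x_i-R$, for particle $i$ and a fixed nucleus;
- $y_a=\alpha x_i-\beta x_j$ with $\alpha,\beta>0$ and $\alpha^2+\beta^2=1$, for a pair of particles.

Each pair $(i,R)$ or $\{i,j\}$ is listed at most once. For real coefficients $q_a,q_a'$, with some $q_a\neq0$, put
$$K=-\Delta+\sum_a\frac{q_a'}{|y_a|},\qquad W=\sum_a\frac{q_a}{|y_a|},\qquad H=K+W=-\Delta+V .$$
Both $K$ and $H$ are self-adjoint on $H^2$. Fix $\theta\in(0,1]$ and define
$$S=e^{-i(1-\theta)\tau K}e^{-i\tau W}e^{-i\theta\tau K},\qquad E_n=S^n-e^{-iTH},\qquad \tau=T/n.$$
The case $\theta=1$ covers the molecular splittings of [1] and [3]. The case $\theta=1/2$ covers the Strang splitting of [4].

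Write $a\sim b$ if the terms $a$ and $b$ involve a common particle; in particular $a\sim a$. Let $M$ be the number of terms, and set
$$D=\max_a\#\{b:b\sim a\},\qquad q=\max_a(|q_a|+|q_a'|),\qquad \kappa=q\,(M+D^{3/2}).$$
Let $\mu$ be the smallest of the coefficients $\alpha,\beta$, with $\mu=1$ if there are none. It depends only on mass ratios.

### Results

**Theorem 1 (sharp rate).**

(a) There is a constant $C$, depending only on $\mu$, such that for $0\le s\le 3/4$, $T>0$, $n\geq1$ and $\psi\in H^s$,
$$\|E_n\psi\|\le C\sqrt D\,(1+\kappa^2T)\,(\kappa\tau)^{s}\,\|(\kappa^2-\Delta)^{s/2}\psi\| .$$

(b) For every fixed system, $T>0$ and $s\ge0$,
$$\|E_n\|_{H^s\to L^2}\asymp n^{-\min\{s,\,3/4\}}\qquad(n\to\infty).$$

Write $\psi(t)=e^{-itH}\psi$, and let $\gamma_a\psi(t)$ be its restriction to the collision plane $\{y_a=0\}$, equipped with Euclidean measure. For $N=1$ this is a point value. We show in §2 that $\psi\mapsto\gamma_a\psi(\cdot)$ extends boundedly from $H^{3/4}$ to $L^2((0,T)\times\{y_a=0\})$.

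**Theorem 2 (exact asymptotics).** For every $\psi\in H^{3/4}$ and $T>0$,
$$\lim_{n\to\infty}\frac{\|E_n\psi\|^2}{\tau^{3/2}}=\sqrt{\frac8\pi}\;\zeta(3/2)\sum_a q_a^2\int_0^T\|\gamma_a\psi(t)\|^2\,dt. \tag{1}$$

**Theorem 3 (no collisions).** If $\psi\in H^2$ and the right side of (1) vanishes, then, with $C$ depending only on $\mu$,
$$\|E_n\psi\|\le C\sqrt D\,(1+\kappa^2T)\,\tau\,\|(\kappa^2-\Delta)\psi\| .$$

These theorems have the following consequences.

1. For the kinetic–potential splitting of $-\Delta-|x|^{-1}$ and the ground state $\psi=(8\pi)^{-1/2}e^{-|x|/2}$,
$$\|E_n\psi\|\sim \frac{\zeta(3/2)^{1/2}}{(2\pi)^{3/4}}\;T^{5/4}\,n^{-3/4}.$$
This settles the lower-bound problem of [1, 4] and disproves the expected exponent $1/4$.

2. Suppose that charges are bounded, masses are bounded above and below, and there are $O(N)$ fixed nuclei. Then $D=O(N)$ and $\kappa=O(N^2)$, so the error is $O(N^{15/2}(1+T)\tau^{3/4}\|\psi\|_{H^{3/4}})$. For $T\ge1$ and data of bounded Sobolev norm, $O(N^{10}T^{7/3}\epsilon^{-4/3})$ steps give accuracy $\epsilon$. The bound of [3] gives $O(N^{18}T^5\epsilon^{-4})$.

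3. Theorem 3 applies to one-centre states without radial component, including $p$ orbitals. It also applies to spatially antisymmetric states of identical particles with pair interactions. In both cases the rate on $H^2$ improves from $1/2$ to $1$.

There is no conflict with the one-step result of [4]. The $n$ local errors of size $\tau^{5/4}$ are almost orthogonal, so they add up to $\sqrt n\,\tau^{5/4}$ rather than $n\tau^{5/4}$. The numerics of [2] concern truncated models and finitely many $n$; I have not reanalysed them.

### Method

The main new tool is a smoothing estimate for the Trotter evolution itself, uniform in $\tau$ and without a frequency cutoff (Proposition 7). It replaces the triangle inequality over time steps.

Several ingredients come from earlier work. Smoothing estimates go back to Kato [7] and Kato–Yajima [8]. Treating overlapping pairs by dispersion in a shared variable goes back to Iorio and O'Carroll [9]. Discrete-time dispersive estimates with a frequency filter are used in [10, 5, 6]. Cutting the potential at distance $\sqrt\tau$ is taken from [3]. The interpretation of the error as ionisation, which underlies §5, appears in [2].

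## 2. Preliminaries

### Conventions

A unitary dilation turns $K$ and $W$ into $\ell^2$ times operators of the same form, with coefficients divided by $\ell$. All three theorems are invariant under this change when $T$ is replaced by $\ell^2T$. We therefore assume that $\kappa\le1/2$ is a small constant depending only on $\mu$. We also assume $\tau\le1$, since otherwise the upper bounds follow from $\|E_n\|\le2$.

In §§2–4, implied constants depend only on $\mu$. Inner products are antilinear in the first argument. Put
$$h=\sqrt\tau,\qquad \rho_a=(|y_a|^2+\tau)^{-1/2},\qquad t_j=(j-1+\theta)\tau .$$
For Hilbert-space-valued functions of time, define the continuous and discrete norms
$$\|F\|_c^2=\int_0^T\|F(t)\|^2dt,\qquad \|F\|_d^2=\tau\sum_{j=1}^n\|F(t_j)\|^2 .$$
If $F$ is $C^1$, the fundamental theorem of calculus for $\|F\|^2$ on each step gives
$$\|F\|_d^2\le\|F\|_c^2+2\tau\|F\|_c\|F'\|_c. \tag{2}$$

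Let $\pi_a$ be the linear part of $y_a$, and let $z_a$ be the orthogonal projection of $x$ onto $\ker\pi_a$. Then $(y_a,z_a)$ are Euclidean coordinates, and
$$L^2(\mathbb R^{3N})=L^2(\mathbb R^3;\mathfrak h_a),\qquad \mathfrak h_a=L^2(\ker\pi_a).$$
We have $\pi_b\pi_a^*=c_{ab}I$, where $c_{ab}=0$ for $b\not\sim a$ and $\mu^2\le|c_{ab}|\le1$ for $b\sim a$. Thus $y_b$ depends only on $z_a$ if $b\not\sim a$, while
$$y_b=c_{ab}\big(y_a-Y_{ab}(z_a)\big)\qquad\text{if }b\sim a, \tag{3}$$
with $Y_{ab}$ affine.

We use Hardy's inequality $\||y_a|^{-1}f\|\le2\|\nabla_{y_a}f\|$ and the Sobolev inequalities
$$\|f(y)\|_{\mathfrak h_a}\lesssim\|f\|_{H^2},\qquad \|f(y)-f(0)\|_{\mathfrak h_a}\lesssim|y|^{1/2}\|f\|_{H^2}, \tag{4}$$
where $f(y)$ denotes the restriction of $f$ to $y_a=y$.

By Hardy's inequality, $\|Vf\|\le2\kappa\|\nabla f\|$. Hence $L=H+2\ge1$ and $\|Lf\|\asymp\|f\|_{H^2}$. By interpolation, $\|L^{s/2}f\|\asymp\|f\|_{H^s}$ for $0\le s\le2$.

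### The free evolution

**Lemma 4.** Let $f\in L^2(\mathbb R^3;\mathfrak h)$, where $\mathfrak h$ is a separable Hilbert space. For all $t_0\in\mathbb R$, $t\ne0$ and $Y\in\mathbb R^3$,
$$\tau\sum_{j\in\mathbb Z}\big\|(|y|^2+\tau)^{-1/2}e^{i(t_0+j\tau)\Delta}f\big\|^2+\int_{\mathbb R}\big\||y|^{-1}e^{it\Delta}f\big\|^2dt\lesssim\|f\|^2, \tag{5}$$
$$\big\||y|^{-1}e^{it\Delta}f\big\|\le|t|^{-1}\big\||y-Y|f\big\|. \tag{6}$$
If $f\in H^2$, then also
$$\sup_y\int_{\mathbb R}\|(e^{it\Delta}f)(y)\|_{\mathfrak h}^2\,dt\lesssim\big\||\nabla|^{1/2}f\big\|^2. \tag{7}$$

*Proof.* It suffices to treat scalar Schwartz functions.

For the sum in (5), we may take $t_0=0$ and, by scaling, $\tau=1$. Let $F_J(E)=\sum_{|j|<J}(1-|j|/J)e^{ijE}\ge0$ be the Fejér kernel. The Fourier transform of $(1+|y|^2)^{-1}$ is a multiple of $e^{-|\xi|}/|\xi|$. So the sum with weights $(1-|j|/J)_+$ is a constant multiple of
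$$\iint\frac{e^{-|\xi-\xi'|}}{|\xi-\xi'|}\,F_J(|\xi'|^2-|\xi|^2)\,\hat f(\xi)\overline{\hat f(\xi')}\,d\xi\,d\xi' .$$
The kernel is symmetric and nonnegative. With $r=|\xi|$, its integral over $\xi'$ equals
$$\frac\pi r\int_0^\infty\big(e^{-|r-\sqrt E|}-e^{-r-\sqrt E}\big)F_J(E-r^2)\,dE\lesssim\frac1{1+r}\sum_{l\ge0}e^{-|r-\sqrt{2\pi l}|}\lesssim1 .$$
The first inequality holds because $F_J$ has integral $2\pi$ over each period. The second holds because $[k,k+1)$ contains $O(1+k)$ of the numbers $\sqrt{2\pi l}$. Schur's test and $J\to\infty$ bound the sum in (5). Averaging over $t_0\in[0,\tau]$ and letting $\tau\to0$ bounds the integral.

For (6), apply Hardy's inequality to $e^{-i|y-Y|^2/4t}e^{it\Delta}f$ and use
$$(y-Y+2it\nabla)e^{it\Delta}=e^{it\Delta}(y-Y).$$

For (7), write
$$(e^{it\Delta}f)(y)=\tfrac12(2\pi)^{-3/2}\int_0^\infty e^{-itE}\sqrt E\int_{S^2}e^{i\sqrt E\,\omega\cdot y}\hat f(\sqrt E\omega)\,d\omega\,dE .$$
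Then use Plancherel's theorem in $t$ and Cauchy–Schwarz on $S^2$. ∎

The left sides of (5)–(7) do not change if $e^{it\Delta}$ is multiplied by a time-dependent unitary operator on $\mathfrak h$. We use this repeatedly.

### The exact evolution

**Lemma 5.** For $H'\in\{H,K\}$, all $a$ and all $f\in L^2$,
$$\big\||y_a|^{-1}e^{-itH'}f\big\|_c\lesssim(1+T)^{1/2}\|f\| .$$

*Proof.* By density and unitarity it suffices to take $f\in H^2$ and $T=1$. Let $X<\infty$ be the maximum over $a$ of the left side. Duhamel's formula relative to $e^{it\Delta}$, Minkowski's inequality and (5) give $X\lesssim\|f\|+\kappa X$. Since $\kappa$ is small, the last term can be absorbed. ∎

For $\lambda\ge1$, call $\psi$ *$\lambda$-bandlimited* if $\psi=\mathbf 1_{[1,\lambda^2]}(L)\psi$. In that case $t\mapsto\psi(t)$ is smooth with values in $H^2$, and $H\psi$ is $\lambda$-bandlimited with $\|H\psi\|\le\lambda^2\|\psi\|$. For $0<\delta\le\infty$ put
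$$\Lambda_a(\delta)=\big\|\mathbf 1_{|y_a|\le\delta}|y_a|^{-1}\psi(\cdot)\big\|_c+\big\|\mathbf 1_{|y_a|\le\delta}|y_a|^{-1}\psi(\cdot)\big\|_d .$$

**Lemma 6.** Let $\psi$ be $\lambda$-bandlimited and $B=(1+T)^{1/2}\|\psi\|$. Then
$$\big\||y_a|^{-1}\nabla_{y_a}\psi(\cdot)\big\|_c\lesssim\lambda B, \tag{8}$$
$$\sup_y\int_0^T\|\psi(t,y)\|^2_{\mathfrak h_a}dt\lesssim\lambda B^2, \tag{9}$$
$$\Lambda_a(\delta)\lesssim(1+h\lambda)\min\{1,(\delta\lambda)^{1/2}\}\,B. \tag{10}$$

*Proof.* For (8) and (9) it suffices to take $T=1$. Put $\phi(t)=(H+\lambda^2)\psi(t)$ and $R_\lambda=(\lambda^2-\Delta)^{-1}$. Then $\psi=R_\lambda\phi-R_\lambda V\psi$, and Duhamel's formula for $\phi$ gives
$$\psi(t)=e^{it\Delta}R_\lambda\phi(0)-i\int_0^te^{i(t-t')\Delta}R_\lambda V\phi(t')\,dt'-R_\lambda V\psi(t).$$
By Lemma 5,
$$\|\phi(0)\|+\int_0^1\|V\phi\|\,dt\lesssim\lambda^2\|\psi\|,\qquad \|V\psi(\cdot)\|_c\lesssim\|\psi\|.$$
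For the first two terms, use (5) with $\|\nabla_{y_a}R_\lambda\|\le\lambda^{-1}$, and (7) with $\||\nabla_{y_a}|^{1/2}R_\lambda\|\le\lambda^{-3/2}$. For the last term, use $\|R_\lambda\|_{L^2\to H^2}\lesssim1$ together with Hardy's inequality or (4). This proves (8) and (9).

Lemma 5, estimate (9) and $\int_{|y|\le\delta}|y|^{-2}dy=4\pi\delta$ bound the continuous norm in $\Lambda_a(\delta)$ by $C\min\{1,(\delta\lambda)^{1/2}\}B$. The time derivative satisfies the same bound with an extra factor $\lambda^2$. Now (2) gives (10). ∎

Decompose a general state as $\psi=\sum_{k\ge0}\psi_k$, where $\psi_k=\mathbf 1_{[4^k,4^{k+1})}(L)\psi$. Each $\psi_k$ is $2^{k+1}$-bandlimited, and $\|\psi_k\|\lesssim2^{-ks}\|\psi\|_{H^s}$ for $0\le s\le2$. Summing the square root of (9) over $k$ shows that $\psi\mapsto\gamma_a\psi(\cdot)$ extends boundedly from $H^{3/4}$ to $L^2(0,T;\mathfrak h_a)$.

## 3. Smoothing for the Trotter evolution

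Let $\mathcal S(t)$ be the right-continuous unitary evolution with $\mathcal S(0)=I$ that is generated by $K$ between the times $t_j$ and satisfies $\mathcal S(t_j)=e^{-i\tau W}\mathcal S(t_j-)$. Then $\mathcal S(T)=S^n$.

For each $a$, collect the interactions that share a particle with $a$:
$$I_a=\sum_{b\sim a}\frac{q_b'}{|y_b|},\qquad J_a=\sum_{b\sim a}\frac{q_b}{|y_b|}.$$
Define $\mathcal S_a(t)$ in the same way as $\mathcal S(t)$, with $K-I_a$ and $W-J_a$ in place of $K$ and $W$. The remaining potentials depend only on $z_a$, so
$$\mathcal S_a(t)=e^{it\Delta_{y_a}}\otimes\mathcal U_a(t) \tag{11}$$
with $\mathcal U_a(t)$ unitary on $\mathfrak h_a$. For $v(t)=\mathcal S(t)v_0$ with $v_0\in L^2$, we have
$$\mathcal S_a(t)^*v(t)=v_0-i\int_0^t\mathcal S_a(t')^*I_av(t')\,dt'+\sum_{t_k\le t}\mathcal S_a(t_k)^*(1-e^{i\tau J_a})v(t_k). \tag{12}$$
Between the times $t_k$ this is Duhamel's formula, which extends from $H^2$ to $L^2$ data by Lemma 5. The jumps follow from the definitions.

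**Proposition 7.** For all $a$ and all $v_0\in L^2$,
$$\big\||y_a|^{-1}v\big\|_c+\|\rho_av\|_d\lesssim\sqrt D\,(1+T)^{1/2}\|v_0\| .$$

*Proof.* Splitting time into blocks of at most $\lfloor1/\tau\rfloor$ steps and using unitarity, we may assume $T\le1$. Put
$$X=\max_a\big\||y_a|^{-1}v\big\|_c,\qquad Z=\max_a\|\rho_av\|_d .$$
Both are finite; for $X$ this follows from Lemma 5 on each step.

Fix $a$. Telescoping the product of exponentials gives
$$1-e^{i\tau J_a}=\sum_{b\sim a}m_b,\qquad |m_b|\le\frac{\tau q}{|y_b|}.$$
Write $m_b=m_b^{\rm in}+m_b^{\rm out}$, where $m_b^{\rm in}=\mathbf 1_{|y_b|\le h}\,m_b$. We apply $\mathcal S_a(t)$ to (12) and estimate the contribution of each term to the two norms.

*Initial, integral and outer terms.* We have $|m_b^{\rm out}|\le\sqrt2\,\tau q\rho_b$. By (11), (5) and Minkowski's inequality, these terms contribute at most
$$C\|v_0\|+CDq\,(X+Z)$$
to either norm.

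*Inner terms at least one step old.* Put $f_k=\sum_{b\sim a}m_b^{\rm in}v(t_k)$. For each $b$ and each fixed $z_a$, apply (6) with $Y=Y_{ab}(z_a)$ from (3). Since $|y_b||m_b^{\rm in}|\le\sqrt2\,\tau qh\rho_b$, we obtain for $t>t_k$
$$\big\||y_a|^{-1}\mathcal S_a(t)\mathcal S_a(t_k)^*f_k\big\|\lesssim\frac{\tau qh}{t-t_k}\sum_{b\sim a}\|\rho_bv(t_k)\| .$$
If $t\ge t_j$ and $k<j$, then $\tau/(t-t_k)\le1/(j-k)$. By Young's convolution inequality, these terms contribute at most
$$CDq\,h(1+\log n)\,Z\lesssim DqZ$$
to either norm. Here we used $n\le1/\tau$.

*The most recent inner term.* Because $|v(t_j)|=|v(t_j-)|$ pointwise, we may compute $Z$ from the left limits $v(t_j-)$. Only indices $k<j$ occur in these, so nothing further contributes to $Z$.

For $X$ there remains the term $k=j$ on $[t_j,t_{j+1})$. By (5), these terms together contribute at most $C(\sum_j\|f_j\|^2)^{1/2}$. The function $\sum_bm_b^{\rm in}$ is supported in $\bigcup_{b\sim a}\{|y_b|\le h\}$, and
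$$\Big|\sum_bm_b^{\rm in}\Big|\le2+\sum_b|m_b^{\rm out}|\le2+Dqh\le3 .$$
Therefore
$$\sum_j\|f_j\|^2\le9\sum_{b\sim a}\sum_j\|\mathbf 1_{|y_b|\le h}v(t_j)\|^2\le18DZ^2 .$$

*Conclusion.* Put $\Sigma=D^{-1/2}X+Z$. Then $Dq(X+Z)\le\kappa\Sigma$, and we have shown
$$Z\lesssim\|v_0\|+\kappa\Sigma,\qquad X\lesssim\|v_0\|+\kappa\Sigma+\sqrt D\,Z .$$
Hence $\Sigma\lesssim\|v_0\|+\kappa\Sigma$. For small $\kappa$ this gives $\Sigma\lesssim\|v_0\|$. ∎

## 4. The upper bounds

### An identity for the error

Let $\psi\in H^2$, and let $v(t)=\mathcal S(t)v_0$ with $\|v_0\|=1$. Put
$$\mathcal E=-\langle v(T),E_n\psi\rangle=\langle v(T),\psi(T)\rangle-\langle v_0,\psi\rangle .$$
Then $\|E_n\psi\|=\sup_{v_0}|\mathcal E|$. Differentiating $\langle v,\psi\rangle$ and adding its jumps gives
$$\mathcal E=-i\int_0^T\langle v,W\psi\rangle\,dt+\sum_{j=1}^n\big\langle v(t_j),(1-e^{-i\tau W})\psi(t_j)\big\rangle. \tag{13}$$

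Fix a smooth radial function $\chi:\mathbb R^3\to[0,1]$ that equals $1$ for $|y|\le1/2$ and $0$ for $|y|\ge1$. For $\varepsilon\in(0,1]$ put
$$\delta=\varepsilon h,\qquad W^<=\sum_a\frac{q_a\,\chi(y_a/\delta)}{|y_a|},\qquad W^>=W-W^< .$$
Since $|y|^{-1}$ is harmonic away from $0$, the smooth radial function $p=-\Delta\big((1-\chi)/|y|\big)$ is supported in $|y|\le1$. Moreover,
$$\int p=4\pi,\qquad -\Delta W^>=\sum_aq_a\delta^{-3}p(y_a/\delta).$$

Let $G(t)=\langle v(t),W^>\psi(t)\rangle$. Multiplication by $W^>$ preserves $H^2$. Hence, between the times $t_j$,
$$G'=i\big\langle v,\;(-\Delta W^>)\psi-2\nabla W^>\!\cdot\nabla\psi-W^>W\psi\big\rangle .$$
The jump of $G$ at $t_j$ is $[G]_j=\langle v(t_j),(1-e^{-i\tau W})W^>\psi(t_j)\rangle$.

Let $\sigma$ be the $1$-periodic sawtooth with $\sigma(r)=r$ on $[0,\theta)$ and $\sigma(r)=r-1$ on $[\theta,1)$. Integration by parts on each step gives
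$$\tau\sum_jG(t_j)-\int_0^TG\,dt=\tau\int_0^T\sigma(t/\tau)G'(t)\,dt+\theta\tau\sum_j[G]_j .$$
Inserting this in (13) yields $\mathcal E=\mathcal M+\mathcal I+\mathcal R$, where
$$\mathcal M=-\tau\sum_aq_a\int_0^T\sigma(t/\tau)\,\big\langle v,\delta^{-3}p(y_a/\delta)\psi\big\rangle\,dt,$$
$$\mathcal I=-i\int_0^T\langle v,W^<\psi\rangle\,dt+\sum_j\big\langle v(t_j),(e^{-i\tau W^>}-e^{-i\tau W})\psi(t_j)\big\rangle,$$
$$\mathcal R=\tau\int_0^T\sigma(t/\tau)\big\langle v,2\nabla W^>\!\cdot\nabla\psi+W^>W\psi\big\rangle dt+\sum_j\langle v(t_j),\Theta\,\psi(t_j)\rangle,$$
and
$$\Theta=(1-e^{-i\tau W^>}-i\tau W^>)+i\theta\tau(1-e^{-i\tau W})W^> .$$

Put $A=\sqrt D(1+T)^{1/2}$. We have the pointwise bounds
$$|e^{-i\tau W^>}-e^{-i\tau W}|\le\tau|W^<|,\qquad \tau\delta^{-3}|p(y/\delta)|\lesssim\varepsilon^{-2}\frac{\mathbf 1_{|y|\le\delta}}{|y|},\qquad \mathbf 1_{|y_a|\le\delta}\le\sqrt2\,h\rho_a .$$
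Together with Cauchy–Schwarz, Proposition 7 and $\rho_a\le|y_a|^{-1}$, they give
$$|\mathcal I|+\varepsilon^2|\mathcal M|\lesssim hA\sum_a|q_a|\,\Lambda_a(\delta). \tag{14}$$
For the remainder we use
$$|\nabla W^>\!\cdot\nabla\psi|\lesssim\sum_a\frac{|q_a||\nabla_{y_a}\psi|}{|y_a|^2},\qquad |W^>|\lesssim\varepsilon^{-1}\sum_a|q_a|\rho_a,\qquad|\Theta|\lesssim\tau^2|W^>|\sum_b\frac{|q_b|}{|y_b|}.$$
In each term, place one factor $|y_a|^{-1}$ or $\rho_a$ on $v$. Since $\sum_a|q_a|\le1$, this gives
$$|\mathcal R|\lesssim\varepsilon^{-1}\tau A\max_a\Big(\big\||y_a|^{-1}\nabla_{y_a}\psi(\cdot)\big\|_c+\Lambda_a(\infty)\Big). \tag{15}$$

### Proof of Theorem 1(a)

Take $\varepsilon=1$. For $\lambda$-bandlimited $\psi$, Lemma 6, (14) and (15) give
$$\|E_n\psi\|\lesssim\sqrt D\,(1+T)\big(\tau^{3/4}\lambda^{1/2}+\tau\lambda\big)\|\psi\| .$$
For $\psi\in H^s$ with $0\le s\le3/4$, apply this to the pieces $\psi_k$ with $2^k\le1/\tau$. The resulting sum is controlled by
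$$\sum_{2^k\le1/\tau}\big(\tau^{3/4}2^{k/2}+\tau2^k\big)2^{-ks}\le\tau^s\sum_{2^k\le1/\tau}\big(2^{-k/4}+(\tau2^k)^{1/4}\big)\lesssim\tau^s .$$
The sum of the remaining pieces has norm $\lesssim\tau^s\|\psi\|_{H^s}$, and $\|E_n\|\le2$. ∎

### Proof of Theorem 3

The map $t\mapsto\psi(t)$ is continuous into $H^2$, and $\|\psi(t)\|_{H^2}\lesssim\|\psi\|_{H^2}$. So the hypothesis means that $\gamma_a\psi(t)=0$ for all $t\in[0,T]$ whenever $q_a\ne0$. For these $a$, (4) gives $\Lambda_a(h)\lesssim hT^{1/2}\|\psi\|_{H^2}$. By Hardy's inequality, the maximum in (15) is $\lesssim T^{1/2}\|\psi\|_{H^2}$. Now apply (14) and (15) with $\varepsilon=1$. ∎

## 5. The exact asymptotics

From now on the system and $T$ are fixed, and constants may depend on them. All limits are taken along $\tau=T/n\to0$.

### Radiation from oscillating point sources

Fix a radial function $P\in C_c^\infty(\mathbb R^3)$ and put $P_h(y)=h^{-5/2}P(y/h)$. We use the unitary Fourier transform, and write $\hat P(r)$ for its value on $|\xi|=r$.

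Let $\sigma(r)=\sum_m\sigma_me^{-2\pi imr}$ be any bounded $1$-periodic function. For $g\in L^2(0,T;\mathfrak h_a)$ define
$$\Phi_a[g]=\int_0^T\sigma(t/\tau)\,\mathcal S(T)\mathcal S(t)^*\big(P_h\otimes g(t)\big)\,dt .$$
Since $\||y|P_h\|=\||y|P\|$, Proposition 7 and duality give
$$\|\Phi_a[g]\|\le C_P\,\|\sigma(\cdot/\tau)\,g\|_c, \tag{16}$$
uniformly in $\tau$.

**Proposition 8.** For any family $g_a\in L^2(0,T;\mathfrak h_a)$,
$$\lim_{\tau\to0}\Big\|\sum_a\Phi_a[g_a]\Big\|^2=c(\sigma,P)\sum_a\|g_a\|_c^2,$$
where
$$c(\sigma,P)=4\pi^2\sum_{m\ge1}|\sigma_m|^2\sqrt{2\pi m}\;\big|\hat P(\sqrt{2\pi m})\big|^2 .$$

*Proof.* **Step 1: reductions.** On $\mathfrak h_a$ let
$$H_a=-\Delta_{z_a}+\sum_{b\not\sim a}\frac{q_b+q_b'}{|y_b|}.$$
By (16) and density, we may assume that each $g_a$ is a finite sum
$$g_a(t)=\sum_l\eta_{al}(t)\,e^{-itH_a}\varphi_{al},$$
with $\eta_{al}\in C_c^\infty(0,T)$ and $(\varphi_{al})_l$ orthonormal. For these bounded $g_a$, the right side of (16) is at most $C\|\sigma\|_{L^2(0,1)}$. Also, $c(\sigma,P)$ is continuous in $\sigma\in L^2(0,1)$. So we may assume that $\sigma$ is a trigonometric polynomial.

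The operator $\mathcal U_a(t)$ is a Trotter product for $H_a$, up to partial steps at the two ends that tend strongly to $I$. Trotter's formula converges strongly and locally uniformly in time when the sum of the two generators is self-adjoint [11, Cor. III.5.8]. Hence $\mathcal U_a(t)\to e^{-itH_a}$ strongly. By (16) and dominated convergence, replacing $e^{-itH_a}$ by $\mathcal U_a(t)$ in $g_a$ changes $\Phi_a[g_a]$ by $o(1)$.

**Step 2: the free wave.** For $\eta\in C_c^\infty(0,T)$ define
$$w_\eta(t)=\int_0^t\sigma(t'/\tau)\,\eta(t')\,e^{i(t-t')\Delta}P_h\,dt'\in L^2(\mathbb R^3).$$
With $E=|\xi|^2$, its Fourier transform is
$$\hat w_\eta(t,\xi)=e^{-itE}h^{1/2}\hat P(h\sqrt E)\sum_m\sigma_m\int_0^te^{it'(E-2\pi m/\tau)}\eta(t')\,dt' . \tag{17}$$
One integration by parts gives, uniformly in $t\in[0,T]$,
$$|\hat w_\eta(t,\xi)|\le Ch^{1/2}|\hat P(h\sqrt E)|\sum_m\frac{|\sigma_m|}{1+|E-2\pi m/\tau|}. \tag{18}$$

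Let $\nu(e)=\sqrt e\,|\hat P(\sqrt e)|^2$ for $e\ge0$, and $\nu(e)=0$ for $e<0$. This function is bounded and continuous. Since $d\xi=2\pi\sqrt E\,dE$ on radial functions, (18) gives $\|w_\eta(t)\|\le C$. Writing $\tilde\eta(E)=\int e^{itE}\eta(t)\,dt$, formula (17) gives
$$\|w_\eta(T)\|^2=2\pi\int_{\mathbb R}\nu(\tau E)\Big|\sum_m\sigma_m\tilde\eta(E-2\pi m/\tau)\Big|^2dE .$$
The cross terms tend to zero because $\tilde\eta$ is a Schwartz function. In the $m$th diagonal term, translate $E$ by $2\pi m/\tau$ and use dominated convergence. This yields
$$\|w_\eta(T)\|^2\to4\pi^2\sum_m|\sigma_m|^2\nu(2\pi m)\,\|\eta\|_{L^2}^2=c(\sigma,P)\|\eta\|_{L^2}^2 . \tag{19}$$

We also need a pointwise bound. Radial Fourier inversion reads
$$w_\eta(t,y)=(2\pi)^{-1/2}\int_0^\infty\hat w_\eta(t,\sqrt E)\,\frac{\sin(\sqrt E|y|)}{|y|}\,dE,$$
and
$$\frac{|\sin(\sqrt E|y|)|}{|y|}\le\frac{1+h\sqrt E}{h+|y|}.$$
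Inserting (18) and substituting $e=\tau E$, we get for $\tau\le1/2$
$$|w_\eta(t,y)|\le\frac{Ch^{1/2}\log(1/\tau)}{h+|y|}. \tag{20}$$
Consequently, for each fixed $r>0$,
$$\sup_{t\in[0,T]}\ \sup_{Y\in\mathbb R^3}\Big\|\mathbf 1_{|y-Y|\le r}\Big(1+\frac h{|y-Y|}\Big)w_\eta(t)\Big\|\le C(rh)^{1/2}\log(1/\tau)\to0 . \tag{21}$$

**Step 3: the interactions $b\sim a$ do not affect the wave.** Let $g(t)=\eta(t)\,\mathcal U_a(t)\varphi$ with $\|\varphi\|=1$, and put $u(t)=w_\eta(t)\otimes\mathcal U_a(t)\varphi$. We claim that
$$\|\Phi_a[g]-u(T)\|\to0. \tag{22}$$
By (11),
$$\mathcal S_a(t)^*u(t)=\int_0^t\sigma(t'/\tau)\,\mathcal S_a(t')^*\big(P_h\otimes g(t')\big)\,dt'.$$
Pair this with (12), for $\|v_0\|=1$, and use the product rule:
$$\langle v(T),u(T)-\Phi_a[g]\rangle=i\int_0^T\langle I_av,u\rangle\,dt+\sum_j\big\langle(1-e^{i\tau J_a})v(t_j),u(t_j)\big\rangle .$$
Both $|I_a|$ and $\tau^{-1}|1-e^{i\tau J_a}|$ are at most $q\sum_{b\sim a}|y_b|^{-1}$. Consider one $b\sim a$.

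The region $|y_b|>r$ contributes at most $C/r$, because $u$ is bounded in $L^2$. On $|y_b|\le r$ we use $|y_b|^{-1}\le\rho_b(1+h/|y_b|)$. By Proposition 7, this region contributes at most
$$C\sup_t\big\|\mathbf 1_{|y_b|\le r}(1+h/|y_b|)\,u(t)\big\| .$$
This tends to zero by (3) and (21), applied for each fixed $z_a$. All these bounds are uniform in $v_0$. Letting $\tau\to0$ and then $r\to\infty$ proves (22).

**Step 4: orthogonality.** By Steps 1 and 3,
$$\Phi_a[g_a]=\sum_lw_{\eta_{al}}(T)\otimes e^{-iTH_a}\varphi_{al}+o(1).$$
Orthonormality and (19) give $\|\Phi_a[g_a]\|^2\to c(\sigma,P)\|g_a\|_c^2$. It remains to show that, for $a\ne b$ and fixed $\varphi\in\mathfrak h_a$, $\varphi'\in\mathfrak h_b$,
$$\big\langle w_\eta(T,y_a)\varphi(z_a),\;w_{\eta'}(T,y_b)\varphi'(z_b)\big\rangle\to0 .$$

Suppose first that $a$ and $b$ describe the same particle and two different fixed nuclei. Then $z_a=z_b$ and $y_b=y_a-Y$ with $Y\neq0$. After angular integration in Fourier space, the translation produces the factor $\sin(\sqrt E|Y|)/(\sqrt E|Y|)$. So the inner product is at most
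$$\frac{C}{|Y|}\int_0^\infty|\hat w_\eta||\hat w_{\eta'}|\,dE=O(h),$$
by (18).

In every other case the ranges of $\pi_a^*$ and $\pi_b^*$ intersect only in $0$, so the linear map $x\mapsto(z_a,z_b)$ is injective. By approximation, we may take $\varphi$ and $\varphi'$ compactly supported. The integrand is then supported in a fixed bounded set. On that set the first factor tends to zero in $L^2$ by (21), while the second stays bounded in $L^2$. ∎

### Proof of Theorem 2

By Theorem 1(a), the operators $\tau^{-3/4}E_n:H^{3/4}\to L^2$ are uniformly bounded. The right side of (1) is continuous on $H^{3/4}$. So it suffices to treat a fixed bandlimited $\psi$.

Fix $\varepsilon\in(0,1]$ and use the decomposition of §4. By (14), (15) and Lemma 6,
$$|\mathcal I|\le C\varepsilon^{1/2}\tau^{3/4},\qquad|\mathcal R|\le C_\varepsilon\tau,$$
where $C$ does not depend on $\varepsilon$.

In the $a$th term of $\mathcal M$, replace $\psi(t,y_a,z_a)$ by its trace $g_a(t)=\gamma_a\psi(t)$. By (4),
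$$\big\|\mathbf 1_{|y_a|\le\delta}|y_a|^{-1}(\psi-g_a)\big\|_c\le C\delta .$$
So the argument for (14) shows that this replacement costs at most $C_\varepsilon\tau$.

Take $P=p_\varepsilon:=\varepsilon^{-3}p(\cdot/\varepsilon)$, so that $\tau\delta^{-3}p(y/\delta)=\tau^{3/4}P_h(y)$. Let $\sigma$ be the sawtooth of §4. Taking the supremum over $v_0$ gives
$$\limsup_{\tau\to0}\Big\|\tau^{-3/4}E_n\psi-\sum_a\Phi_a[q_ag_a]\Big\|\le C\varepsilon^{1/2}. \tag{23}$$

The sawtooth has $|\sigma_m|=(2\pi m)^{-1}$ for $m\ge1$. Also $|\hat p(0)|^2=(4\pi)^2/(2\pi)^3=2/\pi$. Hence, as $\varepsilon\to0$,
$$c(\sigma,p_\varepsilon)=4\pi^2\sum_{m\ge1}\frac{|\hat p(\varepsilon\sqrt{2\pi m})|^2}{(2\pi m)^{3/2}}\longrightarrow\frac{8\pi\,\zeta(3/2)}{(2\pi)^{3/2}}=\sqrt{\frac8\pi}\,\zeta(3/2).$$
Combining (23) with Proposition 8 and letting $\varepsilon\to0$ proves (1). ∎

## 6. Proof of Theorem 1(b)

The upper bound follows from Theorem 1(a). For the lower bound, fix $a$ with $q_a\ne0$.

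**The case $s\ge3/4$.** Choose $\psi\in C_c^\infty$ with $\gamma_a\psi\ne0$. By (4), the trace $\gamma_a\psi(t)$ is continuous in $t$. So the limit in (1) is positive.

**The case $0\le s<3/4$.** We use data that focus on a collision at the time $t_n$. The collision planes are distinct and have equal dimension, so there is a point $x_0$ with $y_a(x_0)=0$ and $y_b(x_0)\ne0$ for all $b\ne a$. Take $f\in C_c^\infty(\mathbb R^{3N})$ with $\|f\|=1$, and put
$$f_\tau(x)=\tau^{-3N/2}f\Big(\frac{x-x_0}\tau\Big),\qquad u(t)=e^{i(t-t_n)\Delta}f_\tau,\qquad\psi_\tau=u(0).$$
Then $\|\psi_\tau\|_{H^s}\le C\tau^{-s}$.

For every $b$, Hardy's inequality and (6) with $Y=y_b(x_0)$ give
$$\big\||y_b|^{-1}u(t)\big\|\le C\min\Big\{\frac1\tau,\ \frac{\tau}{|t-t_n|}\Big\}.$$
Therefore
$$\int_0^T\big\||y_b|^{-1}u(t)\big\|\,dt+\tau\sum_{j<n}\big\||y_b|^{-1}u(t_j)\big\|\le C\tau\log(1/\tau)\to0 .$$
Duhamel's formula, with the potentials acting on the free solution $u$, now gives in $L^2$
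$$\mathcal S(t_n-)\psi_\tau=f_\tau+o(1),\qquad e^{-iTH}\psi_\tau=u(T)+o(1),\qquad e^{-i(T-t_n)K}f_\tau=u(T)+o(1).$$
Since $S^n=e^{-i(T-t_n)K}e^{-i\tau W}\mathcal S(t_n-)$, it follows that
$$\|E_n\psi_\tau\|=\|(e^{-i\tau W}-1)f_\tau\|+o(1).$$
Finally, $\tau W(x_0+\tau x)\to q_a/|\pi_ax|$ almost everywhere. By dominated convergence,
$$\|E_n\psi_\tau\|\to\big\|(e^{-iq_a/|\pi_ax|}-1)f\big\|>0 .$$
Hence $\|E_n\|_{H^s\to L^2}\ge c\,\tau^s$ for all large $n$. ∎

**Remark (other orderings).** Theorems 1(a), 2 and 3 also hold for
$$\tilde S=e^{-i(1-\vartheta)\tau W}e^{-i\tau K}e^{-i\vartheta\tau W},\qquad0\le\vartheta\le1 .$$
This includes the reversed Lie splitting and the other Strang splitting. Indeed, $\tilde S^n=e^{i\vartheta\tau W}S^ne^{-i\vartheta\tau W}$, with $\theta=1$ in $S$. So the two error norms differ by at most
$$\|(e^{-i\vartheta\tau W}-1)\psi\|+\|(e^{-i\vartheta\tau W}-1)\psi(T)\| .$$
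By Hardy's inequality and interpolation, this is $\lesssim\tau^s\|\psi\|_{H^s}$ for $0\le s\le1$. By density it is $o(\tau^{3/4})$ for each $\psi\in H^{3/4}$.
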